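\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\bk}{{\boldsymbol{k}}}
\newcommand{\bi}{{\boldsymbol{i}}}
\newcommand{\bj}{{\boldsymbol{j}}}
\newcommand{\bl}{{\boldsymbol{l}}}
\newcommand{\bsigma}{{\boldsymbol{\sigma}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title{A decision procedure for ordered fields equipped with an automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

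\begin{document}

\maketitle

\section{Introduction}

An {\em ordered difference field} is an ordered field together with an order-preserving automorphism $\sigma$. These are the fields in which non-oscillating solutions of difference equations live. Examples are the fields of germs at $+\infty$ of continuous real functions that are stable under $f(x)\mapsto f(x\pm1)$, and the field $\T$ of transseries with $f(x)\mapsto f(x+1)$ or with $f(x)\mapsto f(e^x)$. The most basic question about them is the one that Tarski settled for ordered fields: does a given finite system of equations and inequalities have a solution? We prove that this question is decidable.

Without an order the corresponding question is decided by means of the model companion of the theory of difference fields \cite{Mac,CH}. That route is closed here, since by a theorem of Kikyo and Shelah \cite{KS} real closed fields with an automorphism have no model companion; see \cite{LP,Point} for work on restricted classes. Nor can one work with real sequences, where Pogudin, Scanlon and Wibmer \cite{PSW} showed that solvability is undecidable. The linear theory, that of ordered abelian groups with an automorphism, was developed by Dobrowolski and Mennuni \cite{DM}. We know of no earlier decision procedure for the nonlinear problem.

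Every ordered difference field is a valued difference field for its natural valuation, and valued difference fields have a rich Ax--Kochen--Ershov theory. It was built under various hypotheses on the action of $\sigma$ on the value group \cite{BMS,AD,Azgin,Pal}, until Durhan and Onay \cite{DO} removed all of them; see also Rideau \cite{Rideau}, and Dobrowolski, Gallinaro and Mennuni \cite{DGM} for existentially closed models. One hypothesis remains in \cite{DO}: linear difference equations must be solvable in the residue field. It fails whenever $\sigma$ induces the identity there, and so it fails for the natural valuation of {\em every} ordered difference field. Durhan and Onay suggest that results of Ax--Kochen--Ershov type might survive without it. For the shift on $\T$ they restore the hypothesis by coarsening the valuation, and they observe that no coarsening helps with $f(x)\mapsto f(e^x)$.

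Our main results are in Section~\ref{elim}. {\em The universal theory of ordered difference fields is decidable} (Theorem~\ref{decide}). Moreover the theorem of Tarski and Seidenberg extends to difference equations: {\em if a system depends on real parameters, then the set of parameters for which it has a solution in an ordered difference field over $\R$ is semialgebraic, and it can be computed} (Theorem~\ref{seidenberg}). This is false for solvability in a familiar fixed field. For instance, $x\,y(x+1)=(x+b)\,y(x)$ has a nonzero solution in $\R(x)$ exactly when $b$ is an integer. The same proof handles the case excluded in \cite{DO}: the universal theory of valued difference fields of residue characteristic zero with $\sigma$ trivial on the residue field is decidable, and the corresponding sets of complex parameters are constructible. In Section~\ref{padic} we prove decidability for $p$-adically closed fields with an automorphism.

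Instead of coarsening the valuation, we enlarge the residue field. In Section~\ref{coeff} we construct ordered difference fields $\bk$ in which all linear equations and all positive binomial equations can be solved. In Section~\ref{et} we show that {\em any} such $\bk$ is a universal field of coefficients: each ordered difference field over $\R$ with value group $\Gamma$ embeds into the Hahn difference field $\bk((t^\Gamma))$. Here the theory of immediate extensions from \cite{DO} is the essential tool. As the choice of $\bk$ is immaterial, we never have to understand its theory. We obtain a recursive set of axioms, far from complete, every model of which solves every solvable system. So solvability and unsolvability can both be certified by finite proofs.

Section~\ref{appl} contains applications. One can decide whether a semialgebraic graph has a finite semialgebraic colouring. The transseries with the shift can serve as $\bk$, so that every ordered difference field, including $\T$ with $f(x)\mapsto f(e^x)$, embeds into some $\T((t^\Gamma))$. We also show that one further alternation of quantifiers leads to undecidability. Our algorithm is a search for proofs, and we obtain no bound on its running time.

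\section{Preliminaries}\label{prelim}

\noindent
All fields have characteristic zero, and so do all residue fields except those of $p$-adic valuations. We follow the notation of \cite{DO} and number its results as in the arXiv version.

\bigskip\noindent
{\bf Modules.} Put $\Lambda=\Z[\sigma,\sigma^{-1}]$. The multiplicative group of a difference field is a $\Lambda$-module, and we write its action as $a\mapsto a^\tau$. A $\Lambda$-module is {\em $\tau$-divisible} if $\tau$ acts on it surjectively, and {\em $\Lambda$-divisible} if this holds for all nonzero $\tau\in\Z[\sigma]$. The word {\em torsion-free} refers to the underlying abelian group.

A module $A$ is {\em algebraically compact} if every system of linear equations over $A$, in any number of unknowns, is solvable as soon as its finite subsystems are. Equivalently, morphisms into $A$ extend along pure embeddings. Over a countable ring, every $\aleph_1$-saturated module is algebraically compact \cite[Section 10.7]{Hodges}. Algebraic compactness is used in \cite{DGM} to find equivariant cross-sections, and part (ii) below is in the same spirit.

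\begin{lemma}\label{extend}
Let $A$ be a $\Lambda$-divisible $\Lambda$-module.
\begin{enumerate}
\item[(i)] If $A$ is torsion-free, then $A$ is injective.
\item[(ii)] If $A$ is algebraically compact and $B_0\subseteq B$ are $\Lambda$-modules with $B/B_0$ torsion-free, then every morphism $f:B_0\to A$ extends to $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), $A$ is a divisible module over the principal ideal domain $\Q\otimes\Lambda$. So it is injective over that ring, and hence over $\Lambda$, as $\Q\otimes-$ is exact.

For (ii) we write additively. By algebraic compactness it suffices to find, for each finitely generated subgroup $H$ of $B$, an additive extension $g$ of $f$ to $B_0+H+\sigma H$ with $g(\sigma h)=\sigma g(h)$ for $h\in H$. Let $\bar H$ be the image of $H$ in $B/B_0$. The group $\bar H+\sigma\bar H$ is free of finite rank $s$, so $f$ has an additive extension $g_0$ to $B_0+H+\sigma H$. The additive map $c(h)=g_0(\sigma h)-\sigma g_0(h)$ on $B_0+H$ vanishes on $B_0$, and so is defined on $\bar H$. We can take $g=g_0+u$ once we have an additive $u:\bar H+\sigma\bar H\to A$ with
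$$\sigma u(h)-u(\sigma h)=c(h)\qquad(h\in\bar H).$$
Let $r$ be the rank of $\bar H$. After a choice of bases this is a system $(\sigma P_1-P_2)z=c$ with $z\in A^s$, where $P_1,P_2$ are integer $r\times s$ matrices and $P_1$ has rank $r$. Some $r\times r$ submatrix $P$ of $\sigma P_1-P_2$ therefore has nonzero determinant $\tau\in\Z[\sigma]$. Since $P\operatorname{adj}(P)=\tau I$, the matrix $P$ maps $A^r$ onto $A^r$, and the system is solvable.
\end{proof}

\medskip\noindent
{\bf Valued difference fields.} In a valued difference field $K$ we write $v$, $\ca O$, $\fr m$, $\Gamma$ for the valuation, its ring, its maximal ideal and its value group, with $\sigma(\ca O)=\ca O$. Then $\Gamma$ is an {\em ordered difference group}, that is, an ordered abelian group with an order-preserving automorphism. Given a difference field $\bk$ and an ordered difference group $\Gamma$, the {\em Hahn difference field} $\bk((t^\Gamma))$ carries the automorphism
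$$\sum_\gamma c_\gamma t^\gamma\ \longmapsto\ \sum_\gamma \sigma(c_\gamma)t^{\sigma(\gamma)}.$$
If $\bk$ is ordered, a series is positive when its leading coefficient is. A valued difference field is {\em maximal} if it has no proper immediate extension. Hahn fields are maximal, and every valued difference field has a maximal immediate extension.

A difference field is {\em linear difference closed} if every nonzero operator $\sum_{i\le n} a_i\sigma^i$ over it acts on it surjectively.

Let $G(x)$ be a $\sigma$-polynomial of order $\le n$ over $K$. For $\bi\in\N^{n+1}$ put $|\bi|=\sum i_j$ and $\bsigma^{\bi}\gamma=\sum i_j\sigma^j(\gamma)$, and let $G_{(\bi)}(a)$ be the coefficient of $\prod_j\sigma^j(x)^{i_j}$ in $G(a+x)$. The pair $(G,a)$ is in {\em $\sigma$-hensel configuration}, with radius $\gamma\in\Gamma$, if $G$ is nonconstant,
$$v(G(a))=\min_{|\bi|=1}\ v(G_{(\bi)}(a))+\bsigma^{\bi}\gamma,$$
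and $v(G_{(\bj)}(a))+\bsigma^{\bj}\gamma<v(G_{(\bj+\bl)}(a))+\bsigma^{\bj+\bl}\gamma$ whenever $\bj,\bl\ne0$ and $G_{(\bj)}\ne0$. We call $K$ {\em $\sigma$-henselian} if in this situation $G$ always has a zero $b\in K$ with $v(b-a)=\gamma$. This notion, which goes back to \cite{Azgin}, is expressed by a recursive set of first-order axioms. We need the following results, which are Corollary~5.6, Theorem~5.8 and Corollary~5.10 of \cite{DO}.

\begin{fact}\label{DOfact}
Let $E$ be a valued difference field whose residue field is linear difference closed.
\begin{enumerate}
\item[(a)] If $E$ is maximal, then it is $\sigma$-henselian.
\item[(b)] Any two maximal immediate extensions of $E$ are isomorphic over $E$.
\item[(c)] If $M$ is a $\sigma$-henselian, $\kappa$-saturated extension of $E$ with $\kappa>|\Gamma_E|$, then every maximal immediate extension of $E$ embeds into $M$ over $E$.
\end{enumerate}
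\end{fact}

\begin{lemma}\label{hensel}
If $K$ is $\sigma$-henselian, then the difference field $K$ is linear difference closed, and the module $1+\fr m$ is $\Lambda$-divisible and injective.
\end{lemma}
\begin{proof}
Let $G(x)=\sum a_i\sigma^i(x)-b$ with $b\ne0$ and some $a_i\neq 0$. Then $(G,0)$ is in $\sigma$-hensel configuration, the radius being the largest of the elements $\sigma^{-i}(v(b/a_i))$ with $a_i\ne0$. So $G$ has a zero.

Next let $1\ne u\in1+\fr m$ and $0\ne\tau\in\Z[\sigma]$. Write $\tau=\tau_1-\tau_2$, where $\tau_1,\tau_2\in\N[\sigma]$ have no power of $\sigma$ in common, and put $G(x)=x^{\tau_1}-ux^{\tau_2}$. If $\bj\ne0$ and $G_{(\bj)}\ne0$, then exactly one of the two monomials contributes to $G_{(\bj)}$, so $v(G_{(\bj)}(1))=0$. Hence $(G,1)$ is in $\sigma$-hensel configuration, the radius being the largest of the positive elements $\sigma^{-i}(v(1-u))$ with $\sigma^i$ occurring in $\tau$. This gives $b\in1+\fr m$ with $b^\tau=u$. Finally $1+\fr m$ is torsion-free, so Lemma~\ref{extend}(i) applies.
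\end{proof}

\medskip\noindent
{\bf The real and the complex case.} We treat two cases in parallel. In the {\em real case}, fields are ordered, automorphisms and embeddings preserve the order, and valuation rings are convex; we put $F=\R$ and $K^+=K^{>0}$, and $C$ denotes a real closed field. In the {\em complex case} there is no order; we put $F=\C$ and $K^+=K^\times$, and $C$ denotes an algebraically closed field.

\begin{definition}
A $C$-field is a valued difference field $K\supseteq C$ such that $\sigma$ is the identity on $C$ and $\ca O=C+\fr m$.
\end{definition}

\noindent
An {\em ordered difference field over $\R$} is one that contains $\R$ and whose automorphism fixes $\R$ pointwise. It is an $\R$-field for the natural valuation, whose ring is the convex hull of $\R$.

\begin{lemma}\label{constants}
\begin{enumerate}
\item[(i)] Every ordered difference field embeds into one over $\R$.
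\item[(ii)] Every valued difference field in which $\sigma$ is trivial on the residue field embeds into a $C$-field, for some algebraically closed $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The automorphism extends to the real closure, where it fixes the real algebraic numbers. These form an elementary subfield of $\R$. By compactness, the fixed field of some elementary extension contains a copy of $\R$.

(ii) Let $(\xi_i)$ be a transcendence basis over $\Q$ of the residue field $\bar K$ of $K$. Adjoin indeterminates $c_i$ with $\sigma(c_i)=c_i$. The Gauss valuation on $K'=K((c_i)_i)$ is $\sigma$-invariant, and $\sigma$ is trivial on its residue field $\bar K((\bar c_i)_i)$. Compose it with a place of that field onto $\bar K$ which is the identity on $\bar K$ and sends $\bar c_i$ to $\xi_i$. Then $K'$ is a valued difference field extension of $K$ with the same residue difference field. Extend the valuation to the algebraic closure $K''$ of $K'$. The group $\operatorname{Gal}(K''/K')$ is transitive on such extensions, and the stabilizer of one maps onto the absolute Galois group of $\bar K$. So $\sigma$ has an extension to $K''$ that preserves the valuation ring and is trivial on the residue field. The algebraic closure $C$ of $\Q((c_i)_i)$ in $K''$ is trivially valued and maps onto the residue field. For $c\in C$ we have $\sigma(c)-c\in C\cap\fr m=\{0\}$.
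\end{proof}

\section{Ordered Difference Groups}\label{groups}

\noindent
We first settle the linear problem, in the language $\{0,+,-,<,\sigma\}$. It follows quickly from \cite[Theorem B]{DM}, according to which every ordered difference group embeds into an ordered real vector space with an $\R$-linear order-preserving automorphism. Related positivity questions for modules over polynomial rings are treated in \cite{EMT}.

\begin{lemma}\label{linear}
It is decidable whether an existential sentence holds in some ordered difference group.
\end{lemma}
\begin{proof}
After introducing variables for the iterates of $\sigma$, we may write the sentence as $\exists x\,\psi(x,\sigma(x))$, where $x=(x_1,\dots,x_n)$ and $\psi$ is a quantifier-free formula of ordered groups. Let $W$ be $\R^{2n}$ with the lexicographic order. We claim that the sentence holds in some ordered difference group if and only if there are $a,b\in W^n$ with $\psi(a,b)$ and
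$$\sum c_ia_i>0\iff\sum c_ib_i>0\qquad\text{for all }c\in\R^n.$$
This condition is a sentence about the real field, so the claim suffices.

If the sentence has a witness $a$, we may assume by \cite{DM} that it lies in an ordered real vector space on which $\sigma$ is linear. The span of $a$ and $b=\sigma(a)$ has dimension at most $2n$, and hence embeds into $W$. Conversely, let $a,b$ satisfy the condition. By quantifier elimination for ordered real vector spaces they have the same type. So an automorphism of some elementary extension of $W$ sends $a$ to $b$.
\end{proof}

\begin{definition}
An ordered difference group is universal if it satisfies every existential sentence that holds in some ordered difference group.
\end{definition}

\begin{lemma}\label{universal}
Universality is expressed by a recursive set of axioms, and there is a divisible universal ordered difference group $\Gamma_*$. If $\Gamma'$ is universal and $\kappa$-saturated, then every ordered difference group of size less than $\kappa$ embeds into $\Gamma'$.
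\end{lemma}
\begin{proof}
The first assertion is Lemma~\ref{linear}. For $\Gamma_*$ take the lexicographic direct sum of a sequence of divisible witnesses, one for each satisfiable existential sentence. The last assertion holds because every finite part of the diagram of an ordered difference group is realized in $\Gamma'$.
\end{proof}

\section{Coefficient Fields}\label{coeff}

\begin{definition}
A coefficient field over $C$ is a difference field $\bk\supseteq C$ such that $\sigma$ is the identity on $C$, the field $\bk$ is linear difference closed, and $\bk^+$ is $\Lambda$-divisible.
\end{definition}

In the real case the existence of such fields needs an argument. One cannot simply adjoin a generic solution to a linear equation, because generic solutions may oscillate. Linear {\em differential} equations present no such difficulty, so we start from a differential field and exponentiate the derivation. The resulting field is a valued $D$-field of the kind studied by Scanlon \cite{Scanlon}.

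\begin{lemma}\label{start}
Let $F$ be $\R$, $\C$ or $\Q_p$. There are an elementary extension $\Omega$ of the field $F$ and an automorphism $\sigma$ of $\bk_0=\Omega((t^\Q))$ such that:
\begin{enumerate}
\item[(i)] $\sigma$ fixes $F$ pointwise and preserves the leading term of each series;
\item[(ii)] $\bk_0$ is linear difference closed;
\item[(iii)] if $F$ is $\R$ or $\C$, then $\bk_0^+$ is $\tau$-divisible for all $\tau\in\Z[\sigma]$ with $\tau(1)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given a differential field and an equation $y^{(n)}=\sum_{i<n}a_iy^{(i)}+b$ over it with $n\ge1$, choose algebraically independent $y_0,\dots,y_{n-1}$ in an elementary extension of the underlying field. Put $\partial y_i=y_{i+1}$ for $i<n-1$ and $\partial y_{n-1}=\sum a_iy_i+b$, and extend $\partial$ to the whole of the larger field. Starting from $F$ with the zero derivation and iterating, we obtain $\Omega\succeq F$ with a derivation $\partial$ that vanishes on $F$, such that every nonzero operator in $\Omega[\partial]$ is surjective on $\Omega$.

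Let $\partial$ act coefficientwise on $\bk_0$, and put
$$\sigma=\exp(t\partial)=\sum_{n\ge0}\frac{t^n\partial^n}{n!}.$$
This is an automorphism with inverse $\exp(-t\partial)$, and (i) is clear.

For (ii), put $\nabla=t^{-1}(\sigma-1)=\partial+t\partial^2/2+\cdots$. This operator commutes with $t$, so a nonzero operator $L=\sum a_i\sigma^i$ can be written as $\sum b_i\nabla^i$ with some $b_i\neq 0$. After multiplying by a power of $t$ we may assume $\min v(b_i)=0$. Then
$$L=L_0+\sum_{q\in S}t^qL_q,$$
where $S\subseteq\Q^{>0}$ is well ordered, the operators $L_0,L_q\in\Omega[\partial]$ act coefficientwise, and $L_0=\sum\bar b_i\partial^i\ne0$. Let $R$ be a $\Q$-linear right inverse of $L_0$ on $\Omega$, again acting coefficientwise. Then $LR=1+N$ with $N=\sum_{q\in S}t^qL_qR$. By Neumann's lemma on well-ordered sets, $\sum_j(-N)^j$ is a well-defined inverse of $1+N$. Hence $L$ is surjective.

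For (iii), the module $\bk_0^+/(1+\fr m)\cong\Omega^+\times\Q$ is a divisible group on which $\tau$ acts as the integer $\tau(1)$. The formal logarithm identifies $1+\fr m$ with the additive module $\fr m$. There $\tau$ acts as $\tau(1)+\sum_{j\ge1}t^jL_j$ with $L_j\in\Q[\partial]$, which is invertible by the same geometric series. An extension of one $\tau$-divisible module by another is $\tau$-divisible.
\end{proof}

\begin{theorem}\label{existence}
In both the real and the complex case there is a coefficient field over $F$ which is an $F$-field for a suitable valuation.
\end{theorem}
\begin{proof}
Starting with $\bk_0$, we build a chain of linear difference closed fields $\bk_n$ such that $\bk_n^+$ is $\tau$-divisible whenever $\tau(1)\ne0$. In particular the abelian group $\bk_n^+$ is divisible, so there are an ordered $\Q$-vector space $\Delta$ and a surjective group morphism $\chi:\Delta\to\bk_n^+$. Let $\bk_{n+1}$ be the Hahn field over $\bk_n$ with monomials $s^\delta$, $\delta\in\Delta$, and with the twisted automorphism
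$$\sigma\Big(\sum_\delta c_\delta s^\delta\Big)=\sum_\delta\sigma(c_\delta)\chi(\delta)s^\delta.$$
In the real case this preserves the order, since $\chi$ takes positive values. The field $\bk_{n+1}$ is maximal with residue difference field $\bk_n$. By Fact~\ref{DOfact}(a) and Lemma~\ref{hensel} it is linear difference closed, and its module $1+\fr m$ is $\Lambda$-divisible. Now $\bk_{n+1}^+$ has a filtration with factors $1+\fr m$, $\bk_n^+$ and $\Delta$, and $\sigma$ acts trivially on $\Delta$. So $\bk_{n+1}^+$ is $\tau$-divisible whenever $\tau(1)\ne0$.

The union $\bk$ of the chain is linear difference closed. Since $\chi(\delta)=(s^\delta)^{\sigma-1}$, the module $\bk^+$ is $(\sigma-1)$-divisible. Every nonzero element of $\Z[\sigma]$ has the form $(\sigma-1)^j\tau$ with $\tau(1)\ne0$, so $\bk^+$ is $\Lambda$-divisible.

Choose a place of $\Omega$ onto $F$ that is the identity on $F$. In the real case take the standard part; in the complex case such a place exists because $F$ is algebraically closed. Composing it with the residue maps $\bk_n\to\cdots\to\bk_0\to\Omega$ gives compatible places $\bk_n\to F$. Their union $\pi$ satisfies $\pi\circ\sigma=\pi$, and its valuation ring makes $\bk$ an $F$-field.
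\end{proof}

\section{The Embedding Theorem}\label{et}

\noindent
The next result makes no assumption on the residue difference field of $K$ beyond the existence of a lift. No order is involved.

\begin{theorem}\label{embed}
Let $K$ be a valued difference field with value group $\Gamma$, and let $K_0$ be a difference subfield with $\ca O=K_0+\fr m$. Let $\bk\supseteq K_0$ be linear difference closed, and let $\alpha:K^\times\to\bk^\times$ be a morphism of $\Lambda$-modules which is the identity on $K_0^\times$ and trivial on $1+\fr m$. Then there is a difference field embedding $K\to\bk((t^\Gamma))$ over $K_0$ which sends each $a\in K^\times$ to a series with leading term $\alpha(a)t^{v(a)}$.
\end{theorem}
\begin{proof}
Expand a nonzero $z\in K\otimes_{K_0}\bk$ in a $K_0$-basis of $\bk$, and let $v(z)$ be the least value of a coefficient. Factoring out such a coefficient we get
$$z=a(c+\epsilon),\qquad a\in K^\times,\quad c\in\bk^\times,\quad\epsilon\in\fr m\otimes_{K_0}\bk,$$
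and $v(z)=v(a)$ for any expression of this form. The form is preserved by products and by $\sigma\otimes\sigma$. Hence $K\otimes_{K_0}\bk$ is a domain, and its fraction field $K_1$ is a valued difference field extension of $K$. It has value group $\Gamma$, and its subfield $\bk$ maps isomorphically onto its residue field.

Let $K_2$ be a maximal immediate extension of $K_1$, with maximal ideal $\fr m_2$. By Fact~\ref{DOfact}(a) and Lemma~\ref{hensel}, the module $1+\fr m_2$ is injective. Consider the submodule
$$B=\{a\,\alpha(a)^{-1}u:\ a\in K^\times,\ u\in1+\fr m_2\}$$
of $K_2^\times$. The valuation maps $B$ onto $\Gamma$. If $v(a)=0$, then $a\alpha(a)^{-1}\in1+\fr m$, so the kernel is $1+\fr m_2$. Thus there is a morphism of $\Lambda$-modules $s:\Gamma\to B$ with $v(s(\gamma))=\gamma$, and
\begin{equation}\label{leading}
a\in\alpha(a)\,s(v(a))\,(1+\fr m_2)\qquad(a\in K^\times).
\end{equation}

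A finite sum $\sum c_\gamma s(\gamma)$ with nonzero $c_\gamma\in\bk$ has as its value the least $\gamma$ that occurs. So $s(\gamma)\mapsto t^\gamma$ identifies the valued difference subfield $E=\bk(s(\Gamma))$ of $K_2$ with $\bk(t^\Gamma)$. Both $K_2$ and $\bk((t^\Gamma))$ are maximal immediate extensions of $E$. By Fact~\ref{DOfact}(b) they are isomorphic over $E$. The restriction of an isomorphism to $K$ has the required leading terms by \eqref{leading}.
\end{proof}

\begin{corollary}\label{hahn}
Let $K$ be a $C$-field with value group $\Gamma$ and let $\bk$ be any coefficient field over $C$. In the complex case assume that $\bk$ is $\aleph_1$-saturated. Then $K$ embeds over $C$ into $\bk((t^\Gamma))$ as a valued difference field, and in the real case as an ordered one.
\end{corollary}
\begin{proof}
The residue map is a morphism of $\Lambda$-modules $C^+(1+\fr m)\to C^+\subseteq\bk^+$. The quotient $K^+/C^+(1+\fr m)\cong\Gamma$ is torsion-free. So this morphism extends to $\alpha:K^+\to\bk^+$, by part (i) of Lemma~\ref{extend} in the real case and by part (ii) in the complex case. In the real case put $\alpha(-a)=-\alpha(a)$ for $a>0$, so that $\alpha$ preserves signs. Now apply Theorem~\ref{embed}.
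\end{proof}

\section{Elimination and Decidability}\label{elim}

\noindent
Let $\ca L$ be the language of rings together with $\sigma$ and a predicate for $\ca O$, and with $<$ in the real case. We consider structures
$$(M;\ \ca O,\ C,\ \ca O',\ \bk,\ \fr M),$$
where $(M,\ca O)$ is an $\ca L$-structure and the other entries are unary predicates. Let $\ca T$ be the theory, in a real and a complex version, given by the following axioms.

\medskip\noindent
{\bf Axiom 1.} The subfield $C$ is real closed, respectively algebraically closed, and $(M,\ca O)$ is a $C$-field.

\medskip\noindent
{\bf Axiom 2.} $(M,\ca O')$ is a valued difference field, with maximal ideal $\fr m'$ and value group $\Gamma'$, say. The set $\bk$ is a difference subfield containing $C$, and $\ca O'=\bk+\fr m'$. The set $\fr M$ is a $\Lambda$-submodule of $M^\times$ which the valuation maps isomorphically onto $\Gamma'$.

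\medskip\noindent
{\bf Axiom 3.} $(M,\ca O')$ is $\sigma$-henselian, $\bk$ is linear difference closed, and $\Gamma'$ is universal.

\medskip\noindent
{\bf Axiom 4.} $\ca O\subseteq\ca O'$, $\fr M\subseteq M^+$, and $\bk^+$ is $\Lambda$-divisible.

\medskip\noindent
These axioms form a recursive set, by Lemma~\ref{universal}. They have a model with $C=F$. Indeed, take $\bk$ from Theorem~\ref{existence} and put
$$M_F=\bk((t^{\Gamma_*})),\qquad\fr M=t^{\Gamma_*}.$$
Let $\ca O'$ be the ring of the $t$-adic valuation, and let $\ca O$ be the preimage in $\ca O'$ of the valuation ring of $\bk$. Axiom 3 holds by Fact~\ref{DOfact}(a), and the others are clear.

\begin{lemma}\label{saturated}
Let $M$ be a $\kappa$-saturated structure satisfying Axioms 2 and 3, and let $\Gamma$ be an ordered difference group with $|\Gamma|<\kappa$. Then the valued difference field $\bk((t^\Gamma))$ embeds into $(M,\ca O')$ over $\bk$, with each $t^\gamma$ sent into $\fr M$.
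\end{lemma}
\begin{proof}
By Lemma~\ref{universal} we may assume $\Gamma\subseteq\Gamma'$. Sending $t^\gamma$ to the element of $\fr M$ of value $\gamma$ embeds the valued difference field $\bk(t^\Gamma)$ into $(M,\ca O')$. Now use Fact~\ref{DOfact}(c).
\end{proof}

\begin{proposition}\label{into}
Let $K$ be a $C_K$-field and let $M$ be a $|K|^+$-saturated model of $\ca T$. Then every field embedding $C_K\to C$ extends to an $\ca L$-embedding $K\to(M,\ca O)$.
\end{proposition}
\begin{proof}
Identify $C_K$ with its image. The subfield $\bk$ of $M$ is an $\aleph_1$-saturated coefficient field over $C_K$. Corollary~\ref{hahn} and Lemma~\ref{saturated} give embeddings of valued difference fields
$$K\longrightarrow\bk((t^\Gamma))\longrightarrow(M,\ca O')$$
whose composite $\iota$ is the identity on $C_K$.

We check that $\iota$ is also an embedding for $\ca O$. If $v(a)\ge0$, then $\iota(a)\in C_K+\fr m'\subseteq\ca O$, since $\ca O\subseteq\ca O'$ implies $\fr m'\subseteq\ca O$. If $v(a)<0$, then $\iota(a)$ lies outside $\ca O'$, and so outside $\ca O$.

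In the real case the first embedding preserves the order. The second sends a series with leading coefficient $c$ into $c\,\fr M\,(1+\fr m')$. The elements of $\fr M$ are positive, and so are those of $1+\fr m'$, because $\ca O'$ contains the convex ring $\ca O$ and is therefore convex. So the second embedding preserves the order as well.
\end{proof}

In the next statement, a {\em ring formula} is a quantifier-free formula in the language of ordered rings in the real case, and of rings in the complex case.

\begin{theorem}\label{seidenberg}
From an existential $\ca L$-formula $\phi(z_1,\dots,z_m)$ one can compute a ring formula $\theta(z_1,\dots,z_m)$ with the following properties.
\begin{enumerate}
\item[(1)] If $K$ is a $C$-field, $b\in C^m$ and $K\models\phi(b)$, then $C\models\theta(b)$.
\item[(2)] If $M\models\ca T$, $b\in C^m$ and $C\models\theta(b)$, then $M\models\phi(b)$.
\end{enumerate}
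In particular, the set of $b\in F^m$ such that $\phi(b)$ holds in some $F$-field is defined by $\theta$. It is semialgebraic in the real case and constructible in the complex case.
\end{theorem}
\begin{proof}
We first prove the following claim. {\em Let $K$ be a $C_K$-field and $b\in C_K^m$ with $K\models\phi(b)$. Let $M\models\ca T$, and let $b'\in C^m$ satisfy the same ring formulas as $b$. Then $M\models\phi(b')$.} We may replace $M$ by a $|K|^+$-saturated elementary extension. By quantifier elimination for real closed or algebraically closed fields, there is then an embedding $C_K\to C$ sending $b$ to $b'$. It extends to $K$ by Proposition~\ref{into}. Since $\phi$ is existential, the claim follows.

By Axiom 1 the claim applies when $K$ is itself a model of $\ca T$. So in models of $\ca T$ the truth of $\phi(b)$, for $b\in C^m$, depends only on the ring formulas satisfied by $b$. By compactness there is a ring formula $\theta$ with
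$$\ca T\vdash\forall z_1,\dots,z_m\in C\ \big(\phi(z)\leftrightarrow\theta(z)\big).$$
As $\ca T$ is recursively axiomatized, we find such a $\theta$ by enumerating proofs. This gives (2).

For (1), the theory $\ca T$ is consistent, so the field of constants of $K$ embeds into that of a sufficiently saturated model $M$ of $\ca T$. By the claim, the image of $b$ satisfies $\phi$ in $M$. It therefore satisfies $\theta$, and so does $b$. The last assertion follows from (1), and from (2) applied to $M_F$.
\end{proof}

\begin{theorem}\label{decide}
The following theories are decidable:
\begin{enumerate}
\item[(i)] the universal theory of ordered difference fields;
\item[(ii)] the universal theory of valued difference fields of residue characteristic zero in which $\sigma$ induces the identity on the residue field.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\phi$ be an existential sentence in the relevant language. Compute $\theta$ as in Theorem~\ref{seidenberg}, using the real case for (i) and the complex case for (ii). Here $\theta$ is a quantifier-free sentence about integers, so we can evaluate it. If it is true, then $\phi$ holds in $M_F$, which belongs to the class. Conversely, if $\phi$ holds in a member of the class, then by Lemma~\ref{constants} it holds in a $C$-field, and $\theta$ is true.
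\end{proof}

\begin{remark}
The procedure also covers equations with coefficients in $\Q(x)$, ordered so that $x>\Q$, for the shift $\sigma(x)=x+1$, the dilation $\sigma(x)=2x$, and the Mahler operator $\sigma(x)=x^2$. It suffices to treat $x$ as an unknown and to add the relevant equation together with $x>2$. Indeed, then $\sigma^{-n}(x)>2$ for all $n$, which forces $x>\Q$.
\end{remark}

\section{The $p$-adic Case}\label{padic}

\noindent
A {\em $p$-adic difference field} is a field elementarily equivalent to $\Q_p$, together with an automorphism. We use standard facts about $p$-adically closed fields, for which see \cite{PR}. Their theory is recursively axiomatizable and model complete in the language of rings, and the $p$-adic valuation ring is definable without parameters.

Let $\ca T_p$ be the theory of structures $(M;C,\ca O',\bk,\fr M)$ such that $M$ is a $p$-adic difference field, $C\equiv\Q_p$ is a subfield fixed pointwise by $\sigma$, and Axioms 2 and 3 hold. It is recursively axiomatized. It has the model $\bk_0((t^{\Gamma_*}))$ with $C=\Q_p$, where $\bk_0$ is given by Lemma~\ref{start} for $F=\Q_p$. This field is $p$-adically closed because $\Omega$ is, and $\Q$ and $\Gamma_*$ are divisible.

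\begin{theorem}\label{decidep}
An existential sentence in the language of difference rings holds in some $p$-adic difference field if and only if it follows from $\ca T_p$. The universal theory of $p$-adic difference fields is decidable.
\end{theorem}
\begin{proof}
One direction holds since $\ca T_p$ is consistent. For the other, we embed a given $p$-adic difference field $K$ into an arbitrary sufficiently saturated model $M$ of $\ca T_p$.

The algebraic numbers in $K$ form a henselization of $\Q$ at $p$. This field has no nontrivial automorphism and is isomorphic to an elementary subfield of $\Q_p$. So, after passing to an elementary extension, we may assume that $K$ contains $\Q_p$ and that $\sigma$ fixes it pointwise. By model completeness $\Q_p\preceq K$ as fields. Let $\ca O_p$ be the $p$-adic valuation ring of $K$ and put $\ca O=\ca O_p[1/p]$. This is a $\sigma$-invariant valuation ring with maximal ideal $\fr m=\bigcap_np^n\ca O_p$, and $\ca O=\Q_p+\fr m$ by the completeness of $\Q_p$.

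Let $N$ be the subgroup of $K^\times$ generated by $1+\fr m$ and the elements $\sigma(a)/a$, and let $n\ge1$. By Hensel's lemma the elements of $1+\fr m$ are $n$th powers. The $n$th powers have finite index in $\Q_p^\times$, so each $a\in K^\times$ has the form $cb^n$ with $c\in\Q_p^\times$, and then $\sigma(a)/a=(\sigma(b)/b)^n$. Thus $N$ consists of $n$th powers. It follows that an element of $\Q_p^\times$ which is an $n$th power modulo $N$ is an $n$th power in $K$, and hence in $\Q_p$. Since only $1$ is an $n$th power in $\Q_p^\times$ for all $n$, the map $\Q_p^\times\to K^\times/N$ is a pure embedding of abelian groups.

By saturation we may assume $\Q_p\subseteq C\subseteq M$, and the group $C^\times$ is algebraically compact. So the inclusion $\Q_p^\times\to C^\times$ extends to a group morphism $\alpha:K^\times\to C^\times\subseteq\bk^\times$ that is trivial on $N$. It is a morphism of $\Lambda$-modules, as $\alpha(\sigma(a))=\alpha(a)=\sigma(\alpha(a))$. Theorem~\ref{embed} and Lemma~\ref{saturated} now embed $K$ into $M$.

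Thus the existential sentences that hold in some $p$-adic difference field form a recursively enumerable set. So do those that hold in none, by the completeness theorem.
\end{proof}

\section{Applications to Colourings and Transseries}\label{appl}

\noindent
{\bf Semialgebraic colourings.} View a semialgebraic set $X\subseteq\R^n\times\R^n$ as a directed graph on $\R^n$. A {\em semialgebraic colouring} of $X$ is a partition of $\R^n$ into finitely many semialgebraic sets, none of which contains both ends of an edge. The graph of $x\mapsto x+1$ has none, although it is bipartite. Definable colourings appear for instance in \cite{Marikova}, and decision problems for colourings by arbitrary sets in \cite{Schmerl}. For an ordered field $K\supseteq\R$ we write $X(K)$ for the set defined in $K$ by a quantifier-free definition of $X$.

\begin{theorem}\label{colour}
The following conditions on $X$ are equivalent.
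\begin{enumerate}
\item[(i)] $X$ has no semialgebraic colouring.
\item[(ii)] For every partition of $\R^n$ into finitely many semialgebraic sets and every $N$, some part contains points $x_0,\dots,x_N$ with $(x_j,x_{j+1})\in X$ for $j<N$.
\item[(iii)] There are an ordered difference field $K$ over $\R$ and $a\in K^n$ such that $(a,\sigma(a))\in X(K)$.
\end{enumerate}
In a semialgebraic family of graphs, the parameters for which these conditions hold form a semialgebraic set. If the family is defined over $\Q$, this set can be computed. In particular, it is decidable whether a semialgebraic graph defined over $\Q$ has a semialgebraic colouring.
\end{theorem}
\begin{proof}
Assume (iii) and take a partition as in (ii). For some part $P$ we have $a\in P(K)$, and then $\sigma^j(a)\in P(K)$ and $(\sigma^j(a),\sigma^{j+1}(a))\in X(K)$ for all $j$. Transfer from the real closure of $K$ to $\R$ gives (ii). Clearly (ii) implies (i).

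Assume (i). Consider the condition $(x,y)\in X$ together with the conditions $x\in P\leftrightarrow y\in P$, for all semialgebraic $P\subseteq\R^n$. They are finitely satisfiable, for otherwise the atoms of the Boolean algebra generated by finitely many of the sets $P$ would form a colouring. So an elementary extension of $\R$ contains $a,b$ with $(a,b)\in X$ and with the same type over $\R$. Some further elementary extension has an automorphism over $\R$ sending $a$ to $b$, which gives (iii).

The remaining assertions follow by applying Theorem~\ref{seidenberg} to (iii), with any real coefficients of the family treated as further parameters.
\end{proof}

\medskip\noindent
{\bf Transseries.} Let $\T$ be the ordered field of well-based transseries \cite{ADH}, with the automorphism $f(x)\mapsto f(x+1)$. By \cite[Theorem 8.3]{DO}, which we use only here, $\T$ is $\sigma$-henselian for a certain coarsening of its natural valuation. So it is linear difference closed by Lemma~\ref{hensel}. The logarithm is an isomorphism of $\Lambda$-modules from $\T^{>0}$ onto the additive group of $\T$, so $\T^{>0}$ is $\Lambda$-divisible. Thus $\T$ is a coefficient field over $\R$.

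\begin{corollary}\label{trans}
Every ordered difference field embeds into $\T((t^\Gamma))$ for some ordered difference group $\Gamma$. For a field over $\R$ one can take $\Gamma$ to be the value group of its natural valuation. A finite system of difference equations and inequalities with real coefficients is solvable in some ordered difference field over $\R$ if and only if it is solvable in $\T((t^{\Gamma_*}))$.
\end{corollary}
\begin{proof}
The first two assertions follow from Lemma~\ref{constants}(i) and Corollary~\ref{hahn}. With its natural valuation, $\T((t^{\Gamma_*}))$ expands to a model of $\ca T$ with $C=\R$ and $\bk=\T$, just as $M_\R$ does. Now use Theorem~\ref{seidenberg}.
\end{proof}

This applies to the transseries equipped with any right composition, and in particular with $f(x)\mapsto f(e^x)$. The equation $f(e^x)-f(x)=1$, which obstructs the method of \cite{DO} in that case, becomes $\sigma(y)-y=1$. It is solved in $\T((t^\Gamma))$ by the variable of the new coefficient field.

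\bigskip\noindent
{\bf One more quantifier.} Theorem~\ref{decide}(i) is optimal with respect to alternations of quantifiers.

\begin{proposition}
It is undecidable whether an $\exists\forall$-sentence holds in some ordered difference field.
\end{proposition}
\begin{proof}
For $P\in\Z[c_1,\dots,c_n]$ consider the sentence
\begin{multline*}
\exists x\ \forall c\ \forall y\ \Big(\sigma(x)=x+1\ \wedge{}\\
\Big[\bigwedge_{i\le n}\big(\sigma(c_i)=c_i\wedge y_i\ne0\wedge x\,\sigma(y_i)=(x+c_i)y_i\big)\to P(c)\ne0\Big]\Big).
\end{multline*}
Suppose $\sigma(x)=x+1$. For an integer $c$, the equation $x\sigma(y)=(x+c)y$ has the nonzero solution $x(x+1)\cdots(x+c-1)$ if $c\ge0$, and $1/\big((x-1)\cdots(x+c)\big)$ if $c<0$. So the sentence fails in every ordered difference field if $P$ has an integer zero. On the other hand, take $\R(x)$ with $x>\R$ and the shift. Its fixed field is $\R$, and every nonzero $y$ satisfies $\sigma(y)/y=1+\deg(y)/x+O(x^{-2})$, so the equation forces $c\in\Z$. Hence the sentence holds there if $P$ has no integer zero. The result follows from the unsolvability of Hilbert's tenth problem \cite{Mat}.
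\end{proof}

\end{document}
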